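\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}

\newcommand{\pfbegin}{{\em Proof:}\;}
\newcommand{\pfend}{$\Box$\medskip}
\newcommand{\lra}{\longrightarrow}
\newcommand{\A}{\mathbb{A}}\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\overline{\Q}_p}\newcommand{\Zp}{\overline{\Z}_p}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cX}{\mathcal{X}}
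\newcommand{\ga}{\mathfrak{a}}\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gC}{\mathfrak{C}}\newcommand{\gH}{\mathfrak{H}}
\newcommand{\sF}{\mathsf{F}}\newcommand{\sV}{\mathsf{V}}
\newcommand{\db}{\overline{\partial}}\newcommand{\barX}{\overline{X}}
\newcommand{\mini}{{\mathrm{min}}}\newcommand{\tor}{{\mathrm{tor}}}
\newcommand{\Int}{{\mathrm{Int}}}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Sat}{Sat}\DeclareMathOperator{\Std}{Std}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ima}{Im}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Coherent Cohomology of Minimal Compactifications.]{On the Coherent Cohomology of Certain Minimal Compactifications.}
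\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Harris, Lan, Taylor and Thorne which attaches $p$-adic Galois representations to regular algebraic cuspidal automorphic representations of $GL_n$ over a CM or totally real field. Stokes' theorem places the Hecke eigenvalues in the coherent cohomology of a Baily--Borel compactification, and an induction on the dimension of supports moves them to degree $0$. The argument treats all $p$ alike and uses no $p$-adic analytic geometry.
\end{abstract}

\maketitle

\section*{Introduction}

This paper gives a short proof of the following theorem of Harris, Lan, Taylor and Thorne \cite{hltt} (see corollary \ref{main}).

\begin{ithm}\label{thma}
Fix a prime $p$ and an isomorphism $\imath:\Qp\to\C$. Let $E$ be a totally real or CM field, and let $\pi$ be a cuspidal automorphic representation of $GL_n(\A_E)$ whose infinitesimal character is that of an irreducible algebraic representation of $\Res_{E/\Q}GL_n$. Up to isomorphism there is exactly one continuous semi-simple representation
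\[ r_{p,\imath}(\pi):G_E\lra GL_n(\Qp) \]
with the following property. If $q\neq p$ is a rational prime above which $\pi$ is unramified, then $r_{p,\imath}(\pi)$ is unramified at each prime $v|q$ of $E$, and
\[ r_{p,\imath}(\pi)|_{W_{E_v}}^{\mathrm{ss}}\cong\imath^{-1}\rec_{E_v}(\pi_v|\det|_v^{(1-n)/2}). \]
\end{ithm}

This is the form in which the theorem was published. The 2014 preprint of \cite{hltt} also requires $q$ to be unramified in $E$.

The known proofs share a plan, which \cite{hltt} traces in part to a suggestion of Skinner, and which we also follow. One induces $\pi$ to the unitary group $U(n,n)$, shows that the resulting system of Hecke eigenvalues is a $p$-adic limit of cuspidal ones, and splits the $2n$-dimensional Galois representation so obtained. The difficulty is in the middle step. In \cite{hltt} it is overcome using toroidal compactifications of Kuga--Sato varieties over the ordinary locus, a relative vanishing theorem for these compactifications, overconvergent forms, and weights in rigid cohomology. Scholze \cite{sch} uses perfectoid Shimura varieties, the Hodge--Tate period map and a comparison theorem from $p$-adic Hodge theory; see also Pilloni and Stroh \cite{ps}.

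The work closest to ours is that of Boxer \cite{box} and of Goldring and Koskivirta \cite{gk}, preceded for Hilbert modular varieties by \cite{erx}. At primes of good reduction these authors show that higher coherent cohomology is congruent to holomorphic cusp forms. For this they extend trivializations of powers of the Hodge line bundle on the Ekedahl--Oort strata to Hasse invariants on the closures of the strata, study their behaviour at the toroidal boundary, and use the relative vanishing theorem. Boxer also announced (\cite{box}, section 1.3) that boundary classes in coherent cohomology would then reprove cases of Scholze's theorem.

Here is an outline of our proof, which needs none of the tools just listed. Let $X$ be the Shimura variety for $U(n,n)$, of arbitrary level at $p$, and let $X^\mini$ be its minimal compactification. We take for an integral model $\cX$ of $X^\mini$ a normalization of the minimal compactification of Siegel space. It carries an ample line bundle $\omega$, and the cusp forms of a given weight give a coherent sheaf $\cF$ on it. We never need to know the local structure of $\cX$ or of $\cF$. There are two observations.

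The first is that Hasse invariants need not be extended. Let $\cG$ be a $p$-power torsion coherent sheaf on $\cX$ with an action of the Hecke correspondences. A power $\omega^m$ has a canonical trivialization at each generic point of the support of $\cG$. Its graph is a Hecke stable subsheaf of $\cG\oplus(\cG\otimes\omega^m)$, which is generically isomorphic to both summands. Whatever zeros or poles the trivialization may have, $\cG$ and $\cG\otimes\omega^m$ therefore differ by sheaves with smaller support. Serre's vanishing theorem and induction now show that the Hecke action on $H^i(\cX,\cF)$ is controlled by the action on cusp forms of large weight (proposition \ref{devissage}).

The second is that the cohomology of $GL_n$ reaches $H^*(X^\mini,\cF)$ however $\cF$ behaves at the boundary. Near a zero-dimensional cusp, $X$ is modelled on a torus bundle over $Y\times\R_{>0}$, where $Y$ is a locally symmetric space for $GL_n$. The representation $\pi$ provides compactly supported closed forms $\alpha$ and $\beta$ on $Y$ which pair non-trivially. If $\chi$ is a cut-off function on $\R_{>0}$, then $\db\chi\wedge\alpha$ and $\db\chi\wedge\beta$ have compact support in $X$, and so define coherent cohomology classes on $X^\mini$. Stokes' theorem prevents these two classes from both vanishing (lemma \ref{link} and proposition \ref{cusps}), and either will serve.

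Several ingredients are borrowed. The canonical trivialization is the `Raynaud trick' of Ekedahl and Oort \cite{oort}; we include its proof. Lowering the cohomological degree one stratum at a time is the method of \cite{erx}, \cite{box} and \cite{gk}. Integral models defined by normalization are studied in \cite{lan2}. That the cohomology of arithmetic groups appears in coherent cohomology near a cusp was seen by Freitag \cite{fr} and by Harris and Zucker \cite{hz}. The finiteness argument in lemma \ref{large} is that of Ash and Stevens \cite{as}. The twisting and patching in section \ref{secgal} follow \cite{hltt}, though our proof of lemma \ref{split} is different.

The substantial results that we quote are the existence of Galois representations in the conjugate self-dual case (theorem \ref{selfdual}), the theorems of Borel and Clozel on cuspidal cohomology, the compactifications of Baily--Borel and, for Siegel space at level prime to $p$, of Faltings--Chai (theorem \ref{fc}), Chenevier's theory of determinants, quadratic base change and Sorensen's patching lemma. None of these depends on theorem \ref{thma}. Unlike \cite{sch}, we say nothing about torsion classes.

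\subsection*{Notation}

We use $\imath$ to identify the fields $\Qp$ and $\C$. If $v$ is a prime of a number field $F$, then $q_v$ is the order of its residue field $k(v)$ and $\Frob_v$ is a geometric Frobenius element. The $p$-adic cyclotomic character $\epsilon$ thus has $\epsilon(\Frob_v)=q_v^{-1}$. For an unramified irreducible representation $\sigma$ of $GL_m(F_v)$, let $\Sat(\sigma)$ be the multiset of eigenvalues of $\Frob_v$ on $\rec_{F_v}(\sigma|\det|_v^{(1-m)/2})$. We call $\pi$ {\em regular algebraic} if its infinitesimal character is as in theorem \ref{thma}.

A character $\theta$ of a ring {\em occurs} in a module if there is a non-zero vector on which the ring acts by $\theta$. The image of $H^i_c$ in $H^i$ is written $H^i_\Int$. When a line bundle $\omega$ has been fixed, $\cG(k)$ means $\cG\otimes\omega^k$.

\section{A unitary group and its automorphic forms.}

{\em Let $F$ be a CM field containing an imaginary quadratic field $F_0$, with complex conjugation $c$ and maximal totally real subfield $F^+$. Let $n\geq 2$, let $\ell\neq p$ be an odd prime, and let $N$ be a positive multiple of $p\ell$. Put $g=n[F:\Q]$ and $d=n^2[F^+:\Q]$. This notation stays in force until theorem \ref{overF}.}

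\subsection{The group and its Hecke operators.}

For a $\Q$-algebra $R$ and a matrix $x$ over $F\otimes R$, let $x^*$ be the transpose of $(c\otimes 1)x$. Define a group $G$ over $\Q$ by
\[ G(R)=\{\gamma\in GL_{2n}(F\otimes R):\ \gamma^*J\gamma=J\},\qquad J=\begin{pmatrix}0&1_n\\-1_n&0\end{pmatrix}. \]
We write $\gamma_{ij}$ for the four $n\times n$ blocks of $\gamma$. The condition $\gamma_{21}=0$ defines a parabolic subgroup $P$, which maps onto $\Res_{F/\Q}GL_n$ by $\gamma\mapsto\gamma_{11}$. The kernel is the $d$-dimensional $\Q$-vector space $\Herm$ of hermitian matrices in $M_n(F)$.

Let $\mathcal{D}$ be the different of $F$. The lattice $\Lambda=(\mathcal{D}^{-1})^n\oplus\cO_F^n$ is self-dual for the alternating form $\tr_{F/\Q}(x^*Jy)$. Let $K\subset G(\A^\infty)$ be the group of elements which preserve $\Lambda\otimes\widehat\Z$ and act trivially on $\Lambda/N\Lambda$. It is neat, and $K_p$ is a pro-$p$ group.

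Let $\cV$ be the set of primes of $F$ lying over rational primes which split in $F_0$ and do not divide $N$. Let $S$ be the set of primes not in $\cV$ which divide $N$ or the discriminant of $F$, and let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified outside $S$. As $\cV$ has density one, the conjugates of the $\Frob_v$ with $v\in\cV$ are dense in $G_{F,S}$.

Each $v\in\cV$ determines a direct factor $GL_{2n}(F_v)$ of $G(\A^\infty)$, which meets $K$ in $GL(\Lambda_v)$. Let $\cT$ be the set of double cosets $T_t=KtK$ with $t$ in one of these factors. Let $\cH$ be the {\em free associative} $\Z_p$-algebra on $\cT$. (This will spare us from checking relations between correspondences.) It acts on functions on $G(\A^\infty)/K$, through the usual commutative Hecke algebra, by
\[ (T_tf)(h)=\sum_{u\in KtK/K}f(hu). \]
Let $T_{v,j}\in\cT$ be the double coset of those $t\in GL_{2n}(F_v)$ with $t\Lambda_v\subset\Lambda_v$ and $\Lambda_v/t\Lambda_v\cong k(v)^j$, and put
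\[ P_v(x)=\sum_{j=0}^{2n}(-1)^jq_v^{j(j-1)/2}T_{v,j}x^{2n-j}. \]
We say that a $\Z_p$-algebra homomorphism $\theta:\cH\to\Qp$ is {\em Galois} if there is a continuous semi-simple representation $R_\theta:G_{F,S}\to GL_{2n}(\Qp)$ such that $R_\theta(\Frob_v)$ has characteristic polynomial $\theta(P_v)$ for every $v\in\cV$.

A family $\Pi=(\Pi_v)_{v\in\cV}$ of unramified representations of our direct factors defines a character $\theta_\Pi$ of $\cH$, and the roots of $\theta_\Pi(P_v)$ form the multiset $\Sat(\Pi_v)$. The contragredient family defines $\theta_\Pi^\vee:T_t\mapsto\theta_\Pi(T_{t^{-1}})$. If one of $\theta_\Pi$ and $\theta_\Pi^\vee$ is Galois then so is the other: replace $R$ by $R^\vee\otimes\epsilon^{1-2n}$.

Our only source of Galois representations is the following.

\begin{thm}\label{selfdual}
If $\Pi$ is a cuspidal automorphic representation of $G(\A)$ with $(\Pi^\infty)^K\neq 0$, and $\Pi_\infty$ is cohomological for some algebraic representation of $G$, then $\theta_\Pi$ is Galois.
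\end{thm}

This follows from Shin's base change theorem \cite{shin2} and the conjugate self-dual case for general linear groups (\cite{shin1}, \cite{ch}). For our group it is recorded as theorem 2.3.3 of \cite{acc}.

We will twice use a theorem of Borel (\cite{borel}, corollary 5.5). If the archimedean part of a cuspidal automorphic representation of a reductive group has non-zero relative Lie algebra cohomology in degree $i$, with coefficients in an algebraic representation, then its finite part embeds in the direct limit over all levels of $H^i_\Int$ of the associated local system.

\subsection{Holomorphic forms.}\label{hol}

Let $\gC\subset\Herm\otimes\R$ be the cone of positive definite elements, and let $\gH=\Herm\otimes\R+i\gC$, an open subset of $\Herm\otimes\C\subset M_n(F\otimes\C)$. The group $G(\R)$ acts on $\gH$ by $\gamma Z=(\gamma_{11}Z+\gamma_{12})(\gamma_{21}Z+\gamma_{22})^{-1}$. Put
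\[ X=G(\Q)\backslash(\gH\times G(\A^\infty)/K). \]
This is a smooth variety of dimension $d$. Its minimal compactification $X^\mini$ is normal and projective, and $X^\mini-X$ has codimension $(2n-1)[F^+:\Q]\geq 2$ (see \cite{bb}).

Let $\Std=F^n\otimes\C$, a complex vector space of dimension $g$. We have the automorphy factor
\[ j(\gamma,Z)=\gamma_{11}-(\gamma Z)\gamma_{21}\in GL_n(F\otimes\C)\subset GL(\Std). \]
By a {\em weight} we mean a representation of $GL(\Std)$ of the form
\[ W=\Std^{\otimes i}\otimes(\Std^\vee)^{\otimes i'}\otimes{\det}^{k}\qquad(i,i'\geq 0,\ k\in\Z). \]
It gives a holomorphic vector bundle $\cE_W$ on $X$, whose sections are the $W$-valued functions with $f(\gamma Z,\gamma h)=j(\gamma,Z)f(Z,h)$ for $\gamma\in G(\Q)$. Put $\omega=\cE_{\det^{-1}}$. The derivative of $Z\mapsto\gamma Z$ is $\xi\mapsto j\xi j^*$, of determinant $(\det j)^n$, so that $\Omega^d_X=\omega^n$. Hence, if we put $W'=W^\vee\otimes\det^{-n}$, there is a pairing
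\[ \cE_W\otimes\cE_{W'}\lra\Omega^d_X. \]

By Koecher's principle, for a holomorphic section $f$ of $\cE_W$ the Fourier expansion of each $f(\,\cdot\,,h)$ is supported on positive semi-definite elements of $\Herm$. The section is a cusp form exactly when only definite elements occur. So the product of a cusp form with any holomorphic form is a cusp form. A scalar form which vanishes on $X^\mini-X$ is a cusp form.

\begin{lem}\label{large}
Given $W$, there is a $k_0$ with the following properties. For $k\geq k_0$ the space of cusp forms in $H^0(X,\cE_W(k))$ is spanned by eigenvectors for $\cH$. The characters $\theta$ which occur are Galois and take values in $\Zp$. As $k\geq k_0$ varies, they have only finitely many reductions $\overline\theta:\cH\to\overline\F_p$.
\end{lem}

\pfbegin
The space in question is a direct sum of spaces $(\Pi^\infty)^K$, where $\Pi$ is cuspidal and $\Pi_\infty$ is an irreducible lowest weight module whose lowest type is dual to a constituent of the fibre of $\cE_W(k)$. For $k$ large such a module is in the holomorphic discrete series (\cite{knapp}, theorem 6.6), and so is cohomological for some algebraic representation $\xi$ (\cite{bw}, section II.5). By theorem \ref{selfdual}, $\theta_\Pi$ is Galois.

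By Borel's theorem $\theta_\Pi$ occurs in $H^*(X,\xi)$. Over $\Qp$ this local system can equally be defined by the action of $K_p$ on $\xi$. Choose a $K_p$-stable lattice $\xi^0$ in a model of $\xi$ over a finite extension of $\Q_p$. As $H^*(X,\xi^0)$ is finitely generated, $\theta_\Pi$ is integral, and $\overline\theta_\Pi$ occurs in $H^*(X,\xi^0\otimes\overline\F_p)$. As $K_p$ is pro-$p$, the representation $\xi^0\otimes\overline\F_p$ is a successive extension of trivial ones. Thus $\overline\theta_\Pi$ occurs in the finite dimensional space $H^*(X,\overline\F_p)$.
\pfend

\subsection{The locally symmetric space of the Levi factor.}\label{levi}

The group $P(\R)$ acts on $\gC$ by $y\mapsto\gamma_{11}y\gamma_{11}^*$, compatibly with $\Ima:\gH\to\gC$. Put
\[ Y=P(\Q)\backslash\big((\gC/\R_{>0})\times G(\A^\infty)/K\big). \]
Choose representatives $h_\nu$ for the finite set $P(\Q)\backslash G(\A^\infty)/K$ and let $\Gamma_\nu=P(\Q)\cap h_\nu Kh_\nu^{-1}$. This group is an extension of a neat arithmetic subgroup of $GL_n(F)$ by a lattice in $\Herm$, and $Y=\coprod_\nu\Gamma_\nu\backslash\gC/\R_{>0}$. Thus $Y$ is an orientable manifold of dimension $d-1$, whose components are locally symmetric spaces for $GL_n/F$. None of them is compact, because $n\geq 2$.

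A weight $W$ is a representation of $P(\Q)$ through $\gamma_{11}$, and so gives a local system $\cL_W$ on $Y$. Its cohomology, with or without compact supports, is finite dimensional, and $\cH$ acts on it through the commutative Hecke algebra.

\begin{lem}\label{induced}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $GL_n(\A_F)$ with a non-zero vector fixed by the principal congruence subgroup of level $N$. For some $W$ and $i$, a character $\theta$ occurs in $H^i_\Int(Y,\cL_W)$ such that, for every $v\in\cV$, the roots of $\theta(P_v)$ are
\[ q_v^n\Sat(\pi_v)\amalg\Sat(\pi_{cv}^\vee). \]
\end{lem}

\pfbegin
By lemme 3.14 of \cite{clozel}, $\pi_\infty$ has non-zero relative Lie algebra cohomology with coefficients in an irreducible algebraic representation of $\Res_{F/\Q}GL_n$. As $\Std$ is faithful, this is a direct summand of some weight $W$. By Borel's theorem $\pi^\infty$ embeds, for some $i$, in
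\[ H=\varinjlim_UH^i_\Int\big(GL_n(F)\backslash((\gC/\R_{>0})\times GL_n(\A_F^\infty)/U),\cL_W\big). \]
Since $\Herm$ is dense in $\Herm\otimes\A^\infty$ and acts trivially on $\gC$ and $W$, we have
\[ H^i_\Int(Y,\cL_W)=\big(\Ind_{P(\A^\infty)}^{G(\A^\infty)}H\big)^K\supset\big(\Ind_{P(\A^\infty)}^{G(\A^\infty)}\pi^\infty\big)^K, \]
the induction being unnormalized. The last space contains a non-zero function supported on $P(\A^\infty)K$. The component at $v\in\cV$ of the induced representation is the normalized induction to $GL_{2n}(F_v)$ of $\pi_v|\det|^{-n/2}\otimes\pi_{cv}^\vee|\det|^{n/2}$, where $c$ identifies $F_v$ with $F_{cv}$. This gives the stated roots.
\pfend

\section{Two results on coherent sheaves.}

Nothing in this section is special to Shimura varieties.

\subsection{Hecke sheaves.}

{\em In this subsection and the next, $\cO\subset\Zp$ is the ring of integers of a finite extension of $\Q_p$, and $\cX$ is a projective $\cO$-scheme with an ample line bundle $\omega$.}

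By a {\em correspondence} $t$ we mean a pair of finite $\cO$-morphisms $a,b:\cX_t\to\cX$ with an isomorphism $b^*\omega\cong a^*\omega$. Fix a set $\Sigma$ of correspondences and let $\cH_\Sigma$ be the free associative $\Z_p$-algebra on $\Sigma$. A {\em Hecke sheaf} is a coherent sheaf $\cG$ on $\cX$ with an $\cO_\cX$-linear map
\[ \tau_t:a_*b^*\cG\lra\cG \]
for each $t\in\Sigma$. By the projection formula each $\cG(k)$ is again a Hecke sheaf. We let $t\in\cH_\Sigma$ act on cohomology by
\[ H^i(\cX,\cG)\lra H^i(\cX_t,b^*\cG)=H^i(\cX,a_*b^*\cG)\stackrel{\tau_t}{\lra}H^i(\cX,\cG). \]

\begin{lem}\label{les}
Kernels, images and cokernels of morphisms of Hecke sheaves are Hecke sheaves. A short exact sequence of Hecke sheaves gives a long exact sequence of $\cH_\Sigma$-modules.
\end{lem}

\pfbegin
The first assertion holds because $a_*b^*$ is right exact. Given a short exact sequence $\cG_\bullet=(\cG_1\to\cG_2\to\cG_3)$, let $\cG'_\bullet$ be the short exact sequence obtained from $b^*\cG_\bullet$ by replacing $b^*\cG_1$ by its image in $b^*\cG_2$. The action of $t$ is induced by morphisms of short exact sequences $b^{-1}\cG_\bullet\to\cG'_\bullet$ and $a_*\cG'_\bullet\to\cG_\bullet$, and so commutes with the connecting maps.
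\pfend

\subsection{Frames.}

Let $\lambda$ be a one dimensional vector space over a field. A {\em frame} of $\lambda$ is an equivalence class of non-zero elements of $\coprod_{m\geq 1}\lambda^{\otimes m}$, two elements being equivalent if they have a common tensor power. Frames can be tensored together and can be carried to an extension field. Two frames which become equal over an extension field are equal.

A {\em framing} of $\cX$ is a choice of a frame $s_x$ of $\omega\otimes k(x)$ for every point $x$, closed or not, of the special fibre, such that
\[ a^*s_{a(y)}=b^*s_{b(y)} \]
for every $t\in\Sigma$ and every point $y$ of the special fibre of $\cX_t$. No continuity in $x$ is asked for.

\begin{prop}\label{devissage}
Suppose that $\Sigma$ is finite and that $\cX$ has a framing. Let $\cF$ be a Hecke sheaf without $p$-torsion, let $k_0\in\Z$, and let $\ga_k\subset\cH_\Sigma$ be the annihilator of $\bigoplus_{j=k_0}^kH^0(\cX,\cF(j))$. If $\theta$ occurs in $H^i(\cX,\cF)\otimes_\cO\Qp$, then for every $r\geq 1$ there is a $k$ with $\theta(\ga_k)\subset p^r\Zp$.
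\end{prop}

\pfbegin
Say that a Hecke sheaf $\cG$ has {\em exponent} $u$ if $\ga_k^u$ kills $H^*(\cX,\cG)$ for all large $k$. By lemma \ref{les}, if two terms of a short exact sequence have exponents $u$ and $u'$, then the third has exponent $u+u'$. Put $u_{-1}=0$ and $u_e=4u_{e-1}+1$. We prove the following by induction on $e$.

\smallskip
{\em If $\cG$ is a Hecke subquotient of some $\cF(j)$, is killed by a power of $p$, and has support of dimension at most $e$, then $\cG$ has exponent $u_e$.}
\smallskip

For $e=-1$ the sheaf is zero, so let $e\geq 0$. Write $\cG=\cF_1/\cF_2$ with $\cF_2\subset\cF_1\subset\cF(j)$. For all large $m$, Serre's vanishing theorem shows that $\cG(m)$ has no higher cohomology and that $H^0(\cX,\cG(m))$ is a quotient of $H^0(\cX,\cF_1(m))\subset H^0(\cX,\cF(j+m))$. Thus $\cG(m)$ has exponent $1$ for all large $m$.

Let $I$ be the finite set of points of the support of $\cG$ whose closure has dimension $e$. For $\eta\in I$ the stalk $\cG_\eta$ has finite length. Suppose that $t\in\Sigma$ and $y\in a^{-1}(I)$. As $a$ and $b$ are finite, the closure of $b(y)$ also has dimension $e$. Hence $(b^*\cG)_y$ has finite length, and $\cG_{b(y)}=0$ unless $b(y)\in I$.

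We claim that there are arbitrarily large $m$, and generators $\sigma_\eta$ of the stalks $\omega^m_\eta$ for $\eta\in I$, such that
\begin{equation}\label{agree}
a^*\sigma_{a(y)}=b^*\sigma_{b(y)}\quad\text{as maps}\quad(b^*\cG)_y\lra(b^*\cG(m))_y
\end{equation}
for all $t\in\Sigma$ and all $y\in a^{-1}(I)\cap b^{-1}(I)$. There are only finitely many such pairs $(t,y)$. So by lifting suitable representatives of the frames $s_\eta$ we can arrange that each ratio $a^*\sigma_{a(y)}/b^*\sigma_{b(y)}$ lies in $1+\gm_y$. As $p\in\gm_y$, we have $(1+\gm_y)^{p^h}\subset1+\gm_y^{h+1}$. Replacing each $\sigma_\eta$ by its $p^h$-th power, for any large $h$, proves the claim.

Let $\cG'\subset\cG\oplus\cG(m)$ be the sheaf of pairs $(f,f')$ such that $f'_\eta=\sigma_\eta f_\eta$ at every $\eta\in I$ where they are defined. It is the kernel of a map to the direct sum of the quasi-coherent sheaves obtained by pushing $\cG(m)_\eta$ forward from $\Spec\cO_{\cX,\eta}$. So it is coherent, and its stalk at $\eta\in I$ is the graph of $\sigma_\eta$.

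It is a Hecke subsheaf. Indeed, this need only be checked on stalks at the points $\eta\in I$. There $(a_*b^*\cG')_\eta$ has finite length, and so is the direct sum of the $(b^*\cG')_y$ for $y\in a^{-1}(\eta)$. Only those $y$ with $b(y)\in I$ contribute. By (\ref{agree}), the image of $(b^*\cG')_y$ in $(b^*\cG)_y\oplus(b^*\cG(m))_y$ consists of pairs $(f,(a^*\sigma_\eta)f)$. As $\tau_t$ is $\cO_\cX$-linear, it sends such a pair to $(\tau_tf,\sigma_\eta\tau_tf)\in\cG'_\eta$.

The two projections $\cG'\to\cG$ and $\cG'\to\cG(m)$ are isomorphisms at every $\eta\in I$. Their kernels and cokernels are Hecke subquotients of $\cG$ or of $\cG(m)$, with support of dimension less than $e$. These four sheaves have exponent $u_{e-1}$, and $\cG(m)$ has exponent $1$. So $\cG$ has exponent $4u_{e-1}+1$, and the induction is complete.

Now let $u=u_e$, where $e$ is the dimension of the special fibre, and take $\cG=\cF/p^{ru}$. The module $H^i(\cX,\cF)/p^{ru}$ embeds in $H^i(\cX,\cG)$. So for large $k$ and any $T\in\ga_k$, the operator $T^u$ maps the finitely generated $\cO$-module $H^i(\cX,\cF)$ into $p^{ru}H^i(\cX,\cF)$. Hence $\theta(T)^u\in p^{ru}\Zp$.
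\pfend

\subsection{An application of Stokes' theorem.}

{\em In this subsection we use the complex topology.} Let $\barX$ be a complex projective variety of pure dimension $d$, and let $\jmath:X\to\barX$ be a smooth Zariski open subset whose complement $D$ has dimension at most $d-2$. Let $\cF_1$, $\cF_2$ and $\cK$ be coherent analytic sheaves on $\barX$ with a pairing $\cF_1\otimes\cF_2\to\cK$. Suppose that their restrictions to $X$ are vector bundles $\cE_1$, $\cE_2$ and $\Omega^d_X$. A compactly supported $\db$-closed $(0,i)$-form on $X$ with values in $\cE_\nu$ has a class in $H^i_c(X,\cE_\nu)=H^i(\barX,\jmath_!\cE_\nu)$, and hence a class in $H^i(\barX,\cF_\nu)$.

The next lemma is a coherent analogue of the fact that the classes on the boundary of a compact manifold which extend to the interior form an isotropic subspace.

\begin{lem}\label{link}
Let $\Xi\subset D$ be finite, and let $i_1,i_2>0$ with $i_1+i_2=d-1$. For $\nu=1,2$ let $\phi_\nu$ be a smooth $\cE_\nu$-valued $(0,i_\nu)$-form on $X$, whose support is closed in $\barX-\Xi$, and such that $\db\phi_\nu$ has compact support. If
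\[ \int_X\db(\phi_1\wedge\phi_2)\neq 0, \]
then for at least one $\nu$ the class of $\db\phi_\nu$ in $H^{i_\nu+1}(\barX,\cF_\nu)$ is non-zero.
\end{lem}

\pfbegin
We first check that $H^d_c(X,\Omega^d_X)\to H^d(\barX,\cK)$ is injective. It is enough to see that $H^{d-1}(D,\cK|_D)=0$, where $\cK|_D$ is the restriction as a sheaf of abelian groups. Embed $\barX$ in a projective space, and choose linear forms $l_1,\dots,l_{d-1}$ with no common zero on $D$. Then $D$ is covered by the $d-1$ compact sets
\[ D_i=\{z\in D:\ |l_j(z)|\leq|l_i(z)|\text{ for all }j\}. \]
Any intersection of these is defined, in an affine open subset of $\barX$, by finitely many conditions $f=0$ and $|f|\leq1$ with $f$ regular. It therefore has a basis of Stein neighbourhoods, and by Cartan's theorem B the sheaf $\cK$ has no higher cohomology on it. The Mayer--Vietoris spectral sequence for this closed cover gives $H^i(D,\cK|_D)=0$ for $i\geq d-1$.

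For a sheaf $\cS$ on $\barX$, put $H^i(\Xi^\times,\cS)=\varinjlim H^i(U-\Xi,\cS)$, where $U$ runs over the open neighbourhoods of $\Xi$. For $i>0$ we have $\varinjlim H^i(U,\cS)=0$, and so a Mayer--Vietoris sequence
\[ H^i(\barX-\Xi,\cS)\lra H^i(\Xi^\times,\cS)\stackrel{\delta}{\lra}H^{i+1}(\barX,\cS), \]
which is exact and functorial in $\cS$.

The sheaf $\jmath_!\cE_\nu$ has a soft resolution, the extension by zero of the Dolbeault complex. The form $\phi_\nu$ is a section of this resolution over $\barX-\Xi$, and is closed near $\Xi$. So it has a class $[\phi_\nu]\in H^{i_\nu}(\Xi^\times,\jmath_!\cE_\nu)$, and $\delta[\phi_\nu]=\pm[\db\phi_\nu]$. The same holds for $\phi_1\wedge\phi_2$, which represents $[\phi_1]\cup[\phi_2]$.

Suppose that both classes in the statement vanish. Then the image of each $[\phi_\nu]$ in $H^{i_\nu}(\Xi^\times,\cF_\nu)$ extends to $\barX-\Xi$. So does the cup product of these images in $H^{d-1}(\Xi^\times,\cK)$, which is therefore killed by $\delta$. Thus the class of $\db(\phi_1\wedge\phi_2)$ vanishes in $H^d(\barX,\cK)$, and so in $H^d_c(X,\Omega^d_X)$. This means that it is the exterior derivative of a compactly supported $(d,d-1)$-form, and its integral is $0$.
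\pfend

\section{An integral model.}

{\em From now on $L=\Q_p(e^{2\pi i/N})\subset\Qp$, and $\cO$ is its ring of integers.} For a semi-abelian scheme $A$ we put $\omega_A=\det(\Lie A)^\vee$.

\subsection{Semi-abelian varieties in characteristic $p$.}

\begin{lem}[Ekedahl--Oort]\label{frame}
To each semi-abelian variety $A$ over an algebraically closed field $\kappa$ of characteristic $p$ one can attach a frame $s(A)$ of $\omega_A$, compatibly with homomorphisms of algebraically closed fields and with isogenies of degree prime to $p$.
\end{lem}

\pfbegin
If $A$ has toric part $T$ and abelian part $B$, then $\omega_A=\omega_B\otimes\omega_T$, so we may treat $T$ and $B$ separately. For $T$ take the wedge product of the forms $d\chi/\chi$, as $\chi$ runs through a basis of the character group. A change of basis, or an isogeny of degree prime to $p$, multiplies this by an element of $\F_p^\times$, and so does not change the frame.

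Let $M=H^1_{\mathrm{dR}}(B/\kappa)$ and let $\sigma$ be the Frobenius of $\kappa$. There are a $\sigma$-linear operator $\sF$ and a $\sigma^{-1}$-linear operator $\sV$ on $M$, with $\ker\sV=\im\sF$ and $\ker\sF=\im\sV=H^0(B,\Omega^1)$ (see \cite{oda}). An isogeny of degree prime to $p$ induces an isomorphism of the triples $(M,\sF,\sV)$, and we use nothing but this triple.

From a chain $0=M_0\subset\dots\subset M_r=M$ of distinct subspaces form the chain
\begin{equation}\label{chain}
0=\sV M_0\subset\dots\subset\sV M_r=\sF^{-1}M_0\subset\dots\subset\sF^{-1}M_r=M,
\end{equation}
and delete repetitions. Start with $0\subset M$ and iterate. By induction each chain refines the one before, so we arrive at a chain $M_\bullet$ which is reproduced. Put $\gr_i=M_i/M_{i-1}$. Exactly $r$ of the $2r$ successive quotients in (\ref{chain}) are non-zero, and they are $\gr_1,\dots,\gr_r$. These $2r$ quotients are the outer terms of the $r$ exact sequences
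\[ 0\lra\sF^{-1}M_i/\sF^{-1}M_{i-1}\stackrel{\sF}{\lra}\gr_i\stackrel{\sV}{\lra}\sV M_i/\sV M_{i-1}\lra0. \]
Each sequence has at least one non-zero outer term, and therefore exactly one. So there is a permutation $w$ such that, for each $i$, either $\sV$ or $\sF^{-1}$ induces a $\sigma^{-1}$-linear bijection $\gr_i\to\gr_{w(i)}$.

If $w^m=1$ with $m\geq1$, we get by composition a $\sigma^{-m}$-linear bijection of each line $\det\gr_i$ with itself. It has a non-zero fixed vector, unique up to $\F_{p^m}^\times$. The resulting frame of $\det\gr_i$ does not depend on $m$. As $H^0(B,\Omega^1)=\sV M$ belongs to the chain, $\omega_B$ is a tensor product of some of these lines, and so acquires a frame.
\pfend

\subsection{Siegel varieties.}

Let $\cA/\cO$ be the moduli scheme of principally polarized abelian varieties of dimension $g$ with a symplectic level $\ell$ structure. We recall the following from theorems IV.6.7, V.2.5 and V.5.8 of \cite{fc}. (See also theorem 7.2.4.1 of \cite{lan1}.)

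\begin{thm}[Faltings--Chai]\label{fc}
There are projective $\cO$-schemes $\cA^\tor$ and $\cA^\mini$, containing $\cA$ as a dense open subscheme, and a surjection $\psi:\cA^\tor\to\cA^\mini$ which is an isomorphism over $\cA$, with the following properties.
\begin{enumerate}
\item The universal abelian scheme extends to a semi-abelian scheme $A$ over $\cA^\tor$.
\item There is an ample line bundle $\omega$ on $\cA^\mini$ with $\psi^*\omega=\omega_A$.
\item The fibre of $\psi$ over a geometric point $x$ is connected, and the abelian part of $A$ at any geometric point of this fibre is isomorphic to the base change of an abelian variety $B_x$ which depends only on $x$.
\end{enumerate}
\end{thm}

We also use two facts about semi-abelian schemes over a normal noetherian base (\cite{fc}, I.2.7 and I.2.11). Homomorphisms between their generic fibres extend; and one of constant toric rank is an extension of an abelian scheme by a torus.

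\begin{lem}\label{descend}
For every point $x$ of the special fibre of $\cA^\mini$ there is a frame $s_x$ of $\omega\otimes k(x)$ which pulls back to $s(A_y)$ at every geometric point $y$ of $\cA^\tor$ above $x$.
\end{lem}

\pfbegin
Let $\kappa\supset k(x)$ be algebraically closed. We first show that the frame $s(A_y)$ of $\omega\otimes\kappa$ is the same for all $\kappa$-points $y$ of the fibre. The fibre is connected and projective, so it is enough to let $y$ vary in a smooth connected projective curve $C/\kappa$ mapping to it. Over $C$, the group $A$ is an extension of an abelian scheme by a torus. After replacing $C$ by a finite cover, the torus is split and the abelian scheme is generically constant, hence constant. So the frames $s(A_y)$ are given by a nowhere vanishing section of a power of $\omega_A|_C$. This bundle is pulled back from $x$ and $C$ is proper, so the section is constant.

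Now take $\kappa$ to be an algebraic closure of $k(x)$. Write the common frame as $z\cdot e^m$, with $e$ a basis of $\omega\otimes k(x)$ and $z\in\kappa^\times$. By lemma \ref{frame} the frame is invariant under $\Aut(\kappa/k(x))$. So the finitely many conjugates of $z$ differ by roots of unity. Hence a power of $z$ is purely inseparable over $k(x)$, and a further power lies in $k(x)$.
\pfend

\subsection{The unitary Shimura variety.}

To $(Z,h)\in\gH\times G(\A^\infty)$ attach the quotient of $\Std$ by the image of the lattice $F^{2n}\cap h(\Lambda\otimes\widehat\Z)$ under $(x_1,x_2)\mapsto x_1-Zx_2$. This identifies $X$ with a union of components of the moduli space of principally polarized abelian varieties of dimension $g$ with a compatible action of $\cO_F$ and a level $N$ structure. The bundle $\cE_{\Std}$ is the Lie algebra of the universal abelian scheme $A$. For $T_t\in\cT$ let $X_t$ be defined like $X$, with $K\cap tKt^{-1}$ in place of $K$. There are finite \'etale maps
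\[ a,b:X_t\lra X,\qquad a[Z,h]=[Z,h],\quad b[Z,h]=[Z,ht]. \]
The identity of $\Std$ gives a prime-to-$p$ quasi-isogeny from $a^*A$ to $b^*A$. It identifies $a^*\cE_W$ with $b^*\cE_W$, and $T_t$ acts on sections as $\tr_a\circ b^*$.

More precisely, $X$ is the locus where the Weil pairing of the level structure takes the value $e^{2\pi i/N}$ in a PEL Shimura variety for the similitude group of $G$, whose reflex field is $\Q$; and likewise for $X_t$. So all of these objects are defined over $\Q(e^{2\pi i/N})$ (\cite{ko}, sections 5 and 8). In this subsection and the next we regard them as defined over $L$.

The classifying map $X\to\cA_L$ is finite. We define $\cX$ to be the normalization of $\cA^\mini$ in $X$. It is normal, flat over $\cO$ and finite over $\cA^\mini$, so $\omega$ is ample on it. Moreover $\cX_\C=X^\mini$. Indeed the classifying map extends to a map $X^\mini\to\cA^\mini_\C$ (\cite{pink}, sections 6.2 and 12.3). A power of the pull-back of $\omega$ agrees with the ample bundle of Baily and Borel on $X$, and so everywhere, as the boundary has codimension at least $2$. The map is therefore finite, and its source is normal.

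Applying the tensor construction $W$ to $\Lie A$ gives a vector bundle on $\cA^\tor$, which we also call $\cE_W$. A point $x\in X(\Qp)$ gives a point of $\cA^\tor(\Zp)$, and so a $\Zp$-lattice in the fibre of $\cE_W$ at $x$. We call a section of $\cE_W$, over $X$ or over a finite \'etale cover, {\em integral} if its value at every $\Qp$-point lies in this lattice. A prime-to-$p$ quasi-isogeny extends to semi-abelian models and is an isomorphism on their Lie algebras. Hence $a$ and $b$ define the same notion of integrality on $X_t$.

\begin{lem}\label{extend}
Let $X'\to X$ be finite \'etale and let $\cX'$ be the normalization of $\cX$ in $X'$. A section $f$ of $\omega^k$ over $X'$ extends to $\cX'$ if and only if it is integral.
\end{lem}

\pfbegin
A section which extends is integral, because $\cX'$ is proper. If $f$ does not extend, it has a pole along a prime divisor. This divisor lies in the special fibre, because $\cX'_L-X'$ has codimension at least $2$. Choose a closed point of it, outside the closure of $\cX'_L-X'$, at which $1/f$ is regular and vanishes. By flatness this point lifts to a $\Zp$-point, whose generic point lies in $X'$. The value of $f$ there is not integral.
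\pfend

Thus $\cX=\Proj R$, where $R$ is the graded ring of integral sections of the $\omega^k$ ($k\geq0$) over $X$. Let $R_t$ be the corresponding ring for $X_t$. By the lemma, $\cX_t=\Proj R_t$ is the normalization of $\cX$ in $X_t$ both along $a$ and along $b$, and the isomorphism $b^*\omega\cong a^*\omega$ extends to it. In this way $\cT$ becomes a set of correspondences on $\cX$.

\begin{lem}\label{framed}
The frames of lemma \ref{descend} pull back to a framing of $\cX$.
\end{lem}

\pfbegin
Let $y$ be a point of the special fibre of $\cX_t$. Choose a discrete valuation ring which dominates $\cO_{\cX_t,y}$ and has the same field of fractions. Through $a$ and $b$ its spectrum maps in two ways to $\cA^\mini$, and both maps lift to $\cA^\tor$. The quasi-isogeny extends to the two semi-abelian schemes so obtained. On their bundles $\omega$ it induces the given isomorphism $b^*\omega\cong a^*\omega$, since it does so generically. A multiple of it by an integer prime to $p$ is an isogeny of degree prime to $p$ on the special fibres. Now apply lemma \ref{frame}.
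\pfend

\subsection{Sheaves of cusp forms.}

Fix a weight $W$. For $k\geq0$ let $M_k$ be the $\cO$-module of integral sections of $\cE_W(k)$ over $X$ which become cusp forms over $\C$. Then $M=\bigoplus_kM_k$ is a graded $R$-module.

\begin{lem}\label{sheaf}
The $R$-module $M$ is finitely generated. The associated sheaf $\cF_W$ on $\cX$ is a Hecke sheaf without p-torsion, and has the following properties.
\begin{enumerate}
\item For large $k$ we have $H^0(\cX,\cF_W(k))=M_k$ as $\cH$-modules.
\item The restriction of $\cF_W$ to $X$ is $\cE_W$, and there $\tau_t$ is the trace map.
\item The pairing $\cE_W\otimes\cE_{W'}\to\Omega^d_X$ extends to a pairing $\cF_W\otimes\cF_{W'}\to\omega^n$.
\end{enumerate}
\end{lem}

\pfbegin
The sheaves $\psi_*\cE_W$ and $\psi_*\cE_W^\vee$ are coherent and $\omega$ is ample on $\cA^\mini$. So for all large $m$ both $\cE_W(m)$ and $\cE_W^\vee(m)$ are generated over $\cA$ by finitely many sections defined on all of $\cA^\tor$. These pull back to integral sections on $X$. Pairing with those of $\cE_W^\vee(m)$ embeds $M$ in a finite direct sum of shifts of the noetherian ring $R$. So $M$ is finitely generated and has no $p$-torsion.

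The trace along $a$ is a sum over fibres, and so preserves both integrality and cuspidality. Thus $\phi\otimes f\mapsto\tr_a(\phi\cdot b^*f)$ is a map $R_t\otimes_{b,R}M\to M$, which is $R$-linear through $a$. Passing to sheaves gives $\tau_t$. The first property is now Serre's theorem on finitely generated graded modules.

The variety $X$ is covered by the affine sets $X_h$ on which $h\neq0$, where $h\in R$ runs over homogeneous elements of positive degree which vanish on $\cX_L-X$. The module $\cF_W(X_h)$ is the degree $0$ part of $M[1/ph]$, and is contained in $\cE_W(X_h)$. Take $m$ to be a large multiple of $\deg h$. If $f$ runs over the above generating sections of $\cE_W(m)$, then $hf$ is a cusp form and so lies in $M$. The quotients of these by the appropriate power of $h$ generate $\cE_W(X_h)$. This proves the second property. The third holds because the pairing of two integral sections lies in $R$.
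\pfend

\section{The cohomology of the minimal compactification.}

By flat base change and GAGA, $H^i(\cX,\cF_W)\otimes_\cO\Qp$ is the cohomology $H^i(X^\mini,\cF_W)$ of the corresponding analytic sheaf, compatibly with the action of $\cH$. We study this space first $p$-adically and then over $\C$.

\subsection{Congruences.}

\begin{prop}\label{cohgal}
Every character $\theta$ of $\cH$ which occurs in $H^i(X^\mini,\cF_W)$ is Galois.
\end{prop}

\pfbegin
Choose $k_0$ so that the conclusions of lemma \ref{large} and of the first part of lemma \ref{sheaf} hold for $k\geq k_0$. Let $\T_k$ be the image of $\cH$ in the endomorphisms of $\bigoplus_{j=k_0}^kM_j$, and let $\T=\varprojlim\T_k$. Each $\T_k$ is a finite commutative $\Z_p$-algebra. So $\T$ is a profinite ring, in which the image of $\cH$ is dense. By lemma \ref{large}, the characters occurring in the spaces $M_j\otimes_\cO\Qp$ are Galois and give a continuous injection $\T\to\prod\Zp$.

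The associated representations define a continuous $2n$-dimensional determinant of $G_{F,S}$, in the sense of \cite{chen}, with values in $\prod\Zp$. On a dense set of Frobenius elements its characteristic polynomials have coefficients in the compact subring $\T$. So it comes from a continuous $\T$-valued determinant $\Delta$, for which $\Frob_v$ has characteristic polynomial $P_v$ (\cite{chen}, example 2.32).

We claim that $\T$ is noetherian. By lemma \ref{large} it has only finitely many open maximal ideals, and so is a finite product of profinite local rings $\T_\gm$. The determinant $\Delta\bmod\gm$ has a universal deformation ring, which is a complete noetherian local ring (\cite{chen}, proposition E). Its image in $\T_\gm$ is closed. The image contains the coefficients of the characteristic polynomials of all the $\Frob_v^{\pm1}$, hence the $T_{v,j}$ and $T_{v,2n}^{-1}$, hence the image of $\cH$. So it is all of $\T_\gm$, and the claim follows.

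Let $\mathfrak{j}$ be the Jacobson radical of $\T$. The ring $\T/\mathfrak{j}^2$ is finite, so there is a finite set $\Sigma_0\subset\cT$ such that $\cH_{\Sigma_0}$ maps onto it. Then $\cH_{\Sigma_0}$ maps onto every $\T/\mathfrak{j}^m$. It is therefore dense in $\T$, and maps onto every $\T_k$.

As $H^i(\cX,\cF_W)$ is finitely generated, $\theta$ takes values in the ring of integers $\cO'$ of a finite extension of $\Q_p$. Let $\Sigma$ be any finite subset of $\cT$ containing $\Sigma_0$. By lemma \ref{framed} and proposition \ref{devissage}, for every $r$ the map $\theta:\cH_\Sigma\to\cO'/p^r$ factors through some $\cH_\Sigma/\ga_k=\T_k$. So $\theta|_{\cH_\Sigma}$ is induced by a continuous homomorphism $\T\to\cO'$. This homomorphism is determined by its values on $\cH_{\Sigma_0}$, so it is independent of $\Sigma$, and induces $\theta$ on the whole of $\cH$.

Composing it with $\Delta$ gives a continuous determinant with values in $\cO'$. This is the determinant of a continuous semi-simple representation over $\Qp$ (\cite{chen}, theorem A, and \cite{taylor}, theorem 1), which is the required $R_\theta$.
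\pfend

\subsection{Classes supported near the cusps.}

We return to the notation of section \ref{levi}. Put
\[ X_P=P(\Q)\backslash(\gH\times G(\A^\infty)/K),\qquad \widetilde Y=P(\Q)\backslash(\gC\times G(\A^\infty)/K). \]
There are maps
\[ X\stackrel{\varpi}{\longleftarrow}X_P\stackrel{\Ima}{\lra}\widetilde Y\lra Y. \]
The first is a covering, the second is a bundle of compact tori, and the third is a principal $\R_{>0}$-bundle. On each component $\Gamma_\nu\backslash\gC$ of $\widetilde Y$ define $\hgt(y)=N_{F^+/\Q}\det y$. This makes sense because $N_{F/\Q}\det\gamma_{11}=1$ for $\gamma\in\Gamma_\nu$, and it identifies $\widetilde Y$ with $Y\times\R_{>0}$. For $Q\subset Y$ compact and $\rho>0$, let $X_P(Q,\rho)$ be the set of points of $X_P$ which lie above $Q$ and have $\hgt\geq\rho$. Let $\Xi$ be the finite set of zero-dimensional cusps of $X^\mini$.

\begin{lem}\label{reduction}
For $\rho$ large, $\varpi:X_P(Q,\rho)\to X^\mini-\Xi$ is injective and proper.
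\end{lem}

\pfbegin
The points of $X_P(Q,\rho)$ have representatives $(Z,h_\nu)$ with $\Ima Z\geq\lambda(\rho)1_n$, where $\lambda(\rho)\to\infty$ as $\rho\to\infty$. Suppose that two such representatives are related by $\gamma\in G(\Q)$. The entries of $\gamma$ lie in a fixed lattice in $F$. The standard inequality
\[ (\Ima\gamma Z)^{-1}\geq\gamma_{21}(\Ima Z)\gamma_{21}^* \]
gives $\gamma_{21}\gamma_{21}^*\leq\lambda(\rho)^{-2}1_n$. For large $\rho$ this forces $\gamma\in P(\Q)$, which proves injectivity.

As the least eigenvalue of $\Ima Z$ tends to infinity, $[Z,h_\nu]$ converges in $X^\mini$ to a point of $\Xi$ (see \cite{bb}). So any given neighbourhood of $\Xi$ contains $\varpi X_P(Q,\rho')$ for large $\rho'$. The part of $X_P(Q,\rho)$ where $\hgt\leq\rho'$ is compact, and properness follows.
\pfend

If $\phi$ is an $\cL_W$-valued $i$-form on $\widetilde Y$, let $\phi^\natural$ be the component of type $(0,i)$ of its pull-back to $X_P$. Because $j(\gamma,Z)=\gamma_{11}$ for $\gamma\in P(\Q)$, this is a form with values in $\varpi^*\cE_W$. We have $(d\phi)^\natural=\db(\phi^\natural)$, and $\natural$ respects wedge products, compactness of supports and the action of $\cH$. For compactly supported forms, summation $\varpi_*$ over the fibres of $\varpi$ commutes with $\db$ and with $\cH$.

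By a {\em cut-off} we mean a smooth function $\chi$ of $\hgt$ which is $0$ when $\hgt$ is small and $1$ when $\hgt$ is large. The map $\alpha\mapsto d\chi\wedge\alpha$ induces an isomorphism
\begin{equation}\label{thom}
H^i_c(Y,\cL_W)\lra H^{i+1}_c(\widetilde Y,\cL_W).
\end{equation}
Its inverse is integration over the orbits of $\R_{>0}$. So it does not depend on $\chi$, and it commutes with $\cH$. By lemma \ref{sheaf} the map $H^{i+1}_c(X,\cE_W)\to H^{i+1}(X^\mini,\cF_W)$ also commutes with $\cH$, for on both sides $T_t$ is pull-back along $b$ followed by trace along $a$. We obtain an $\cH$-linear map
\[ \Psi_W:H^i_c(Y,\cL_W)\lra H^{i+1}(X^\mini,\cF_W),\qquad[\alpha]\longmapsto[\varpi_*(d\chi\wedge\alpha)^\natural]. \]

\begin{prop}\label{cusps}
If $\theta$ occurs in $H^i_\Int(Y,\cL_W)$, then either $\theta$ occurs in $H^{i+1}(X^\mini,\cF_W)$, or $\theta^\vee$ occurs in $H^{d-i}(X^\mini,\cF_{W'})$.
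\end{prop}

\pfbegin
Put $i'=d-1-i$. Pair $H^i(Y,\cL_W)$ with $H^{i'}_c(Y,\cL_{W'})$ by
\[ \langle\alpha,\beta\rangle=\int_{X_P}(d\chi\wedge\alpha\wedge\beta)^\natural. \]
The integrand is a compactly supported $(0,d)$-form with values in $\Omega^d$. Integrating first over the tori and then over $\hgt$, we see that on each component of $Y$ this is a non-zero constant multiple of the Poincar\'e pairing. So it is perfect and independent of $\chi$.

For forms $\phi$ and $\phi'$ on $X_P$, one of them compactly supported, we have $\int T_t\phi\wedge\phi'=\int\phi\wedge T_{t^{-1}}\phi'$. Indeed both sides equal the integral of $\phi(Z,ht)\wedge\phi'(Z,h)$ over the cover of level $K\cap tKt^{-1}$. Apply this to $\alpha^\natural$ and $(d\chi\wedge\beta)^\natural$. As (\ref{thom}) commutes with $\cH$, we find that
\[ \langle T_t\alpha,\beta\rangle=\langle\alpha,T_{t^{-1}}\beta\rangle. \]

Choose a $\theta$-eigenvector in $H^i_\Int(Y,\cL_W)$, and lift it to a class $[\alpha]$ in the generalized $\theta$-eigenspace of $H^i_c(Y,\cL_W)$. By the adjunction there is a class $[\beta]$ in the generalized $\theta^\vee$-eigenspace of $H^{i'}_c(Y,\cL_{W'})$ with $\langle\alpha,\beta\rangle\neq0$. Both $i$ and $i'$ are positive, because $Y$ has no compact component.

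Let $Q$ be a compact set containing the supports of the closed forms $\alpha$ and $\beta$. Take $\rho$ as in lemma \ref{reduction}, and a cut-off $\chi$ which vanishes for $\hgt\leq\rho$. By that lemma
\[ \phi_1=\varpi_*(\chi\alpha)^\natural\qquad\text{and}\qquad\phi_2=\varpi_*(\chi\beta)^\natural \]
are smooth forms on $X$ whose supports are closed in $X^\mini-\Xi$, and $\phi_1\wedge\phi_2=\varpi_*(\chi^2\alpha\wedge\beta)^\natural$. The forms $\db\phi_1$ and $\db\phi_2$ have compact support and represent $\Psi_W[\alpha]$ and $\Psi_{W'}[\beta]$. As $\chi^2$ is also a cut-off,
\[ \int_X\db(\phi_1\wedge\phi_2)=\int_{X_P}(d(\chi^2)\wedge\alpha\wedge\beta)^\natural=\langle\alpha,\beta\rangle\neq0. \]
Lemma \ref{link}, applied to the pairing $\cF_W\otimes\cF_{W'}\to\omega^n$, shows that one of $\Psi_W[\alpha]$ and $\Psi_{W'}[\beta]$ is non-zero. So one of the two generalized eigenspaces has non-zero image, and this image contains an eigenvector.
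\pfend

Together with proposition \ref{cohgal} this has the following consequence.

\begin{cor}\label{intgal}
Every character of $\cH$ which occurs in $H^i_\Int(Y,\cL_W)$ is Galois.
\end{cor}

\section{Galois representations.}\label{secgal}

It remains to extract an $n$-dimensional representation from the $2n$-dimensional ones.

\begin{lem}\label{split}
For $v\in\cV$ let $A_v$ and $B_v$ be multisets of $n$ elements of $\Qp^\times$. Suppose that for every $k\geq0$ there is a continuous representation $\rho_k$ of $G_{F,S}$ over $\Qp$ such that, for all $v\in\cV$, the eigenvalues of $\rho_k(\Frob_v)$ are $A_v\amalg q_v^{2k}B_v$. Then there is a continuous semi-simple representation $r$ of $G_{F,S}$ such that, for all $v\in\cV$, the eigenvalues of $r(\Frob_v)$ are $A_v$.
\end{lem}

\pfbegin
We work in the Grothendieck group of continuous finite dimensional representations, the free abelian group on the irreducible ones. An element of it is determined by its traces at the $\Frob_v$. Put $\mu=\epsilon^{-2}$. Comparing traces gives
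\[ \rho_{k+1}-\rho_k=\mu^k(\rho_1-\rho_0). \]
As $\mu$ has infinite order, one sees from determinants that twisting by the powers of $\mu$ permutes the irreducible representations freely. Choose one representation from each orbit. We can then write $\rho_1-\rho_0=(\mu-1)r'+z$, where $z$ is an integral combination of the chosen representations. With $r=\rho_0-r'$ we obtain
\[ \rho_k=r+\mu^kr'+(1+\mu+\dots+\mu^{k-1})z. \]
The sum of the absolute values of the multiplicities in the last term is $k$ times that in $z$. For the other three terms it is bounded. Hence $z=0$.

For large $k$ the elements $r$ and $\mu^kr'$ involve no common irreducible representation. As their sum $\rho_k$ is a true representation, so are $r$ and $r'$. Let $A'_v$ and $B'_v$ be the multisets of eigenvalues of $\Frob_v$ on them. Then $A'_v\amalg q_v^{2k}B'_v=A_v\amalg q_v^{2k}B_v$ for all $k$. For large $k$ no element of $A_v\cup A'_v$ lies in $q_v^{2k}(B_v\cup B'_v)$, so $A'_v=A_v$.
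\pfend

\begin{thm}\label{overF}
Let $F$ be a CM field which contains an imaginary quadratic field, let $n\geq2$, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $GL_n(\A_F)$. There is a continuous semi-simple representation $r:G_F\to GL_n(\Qp)$ with the following property. If $q\neq p$ splits in an imaginary quadratic subfield of $F$ and $\pi$ is unramified above $q$, then $r$ is unramified at every $v|q$, and $r(\Frob_v)$ has eigenvalues $\Sat(\pi_v)$.
\end{thm}

\pfbegin
Choose $F_0\subset F$ and an odd prime $\ell\neq p$. Choose a multiple $N$ of $p\ell$, divisible by no other prime above which $\pi$ is unramified, such that $\pi$ has a non-zero vector of principal level $N$. For $k\geq0$ apply lemma \ref{induced} and corollary \ref{intgal} to $\pi||\det||^k$. This gives a representation of $G_{F,S}$ on which $\Frob_v$, for $v\in\cV$, has eigenvalues
\[ q_v^{n-k}\Sat(\pi_v)\amalg q_v^k\Sat(\pi_{cv}^\vee). \]
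Let $\rho_k$ be its twist by $\epsilon^{n-k}$. Lemma \ref{split}, with $A_v=\Sat(\pi_v)$ and $B_v=q_v^{-n}\Sat(\pi_{cv}^\vee)$, gives a representation $r$ with the required property at all $v\in\cV$. By the Chebotarev density theorem $r$ does not depend on $F_0$, $\ell$ or $N$. Given $q$ as in the statement, we may choose these so that the primes above $q$ lie in $\cV$.
\pfend

\begin{cor}\label{main}
Theorem \ref{thma} is true.
\end{cor}

\pfbegin
Uniqueness follows from the Chebotarev density theorem. For $n=1$ existence is class field theory, applied to an algebraic Hecke character. So let $n\geq2$.

Consider the CM fields $F=EF_0$, where $F_0\not\subset E$ is imaginary quadratic. By theorems III.4.2 and III.5.1 of \cite{ac}, $\pi$ has a base change $\pi_F$, which is regular algebraic. It is cuspidal unless $\pi$ is isomorphic to its twist by the quadratic character of $F/E$. In that case $F/E$ is unramified at every prime where $\pi$ is, so there are only finitely many such $F$. Let $\mathcal{I}$ be the set of the remaining fields $F$. For $F\in\mathcal{I}$ let $r_F$ be the representation which theorem \ref{overF} attaches to $\pi_F$.

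If $\pi_v$ is unramified and $w|v$ has residue degree $f$, then $\pi_{F,w}$ is unramified and $\Sat(\pi_{F,w})$ consists of the $f$-th powers of the elements of $\Sat(\pi_v)$. So the Chebotarev density theorem shows that
\begin{itemize}
\item each $r_F$ is isomorphic to its conjugate under the Galois group of $F/E$;
\item for $F,F'\in\mathcal{I}$ the restrictions of $r_F$ and $r_{F'}$ to $G_{FF'}$ are isomorphic.
\end{itemize}
Moreover every prime of $E$ splits in infinitely many members of $\mathcal{I}$. For such a family of quadratic extensions and of continuous semi-simple representations, the patching lemma of \cite{sor} provides a continuous semi-simple representation $r$ of $G_E$ with $r|_{G_F}\cong r_F$ for all $F\in\mathcal{I}$.

Finally let $q\neq p$ be a prime above which $\pi$ is unramified, and let $v|q$. Choose $F=EF_0\in\mathcal{I}$ with $q$ split in $F_0$, and a prime $w|v$ of $F$. Then $F_w=E_v$ and $\pi_{F,w}=\pi_v$. By theorem \ref{overF}, $r$ is unramified at $v$ and $r(\Frob_v)$ has eigenvalues $\Sat(\pi_v)$. So we may take $r_{p,\imath}(\pi)=r$.
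\pfend

\end{document}
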